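\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\en}{\mathfrak{e}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Spectral determinants and collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the determinant of the Laplacian of an arbitrary closed Riemannian $n$-manifold from above and from below. Up to dimensional constants and a curvature integral, $-\log\det\Delta$ is the integral of the $(-n)$-th power of the volume radius. Hence, when the volume is fixed and the curvature integral is bounded, the determinant tends to zero exactly when the manifold collapses somewhere. This extends to all dimensions the properness of the determinant known for surfaces. In dimension three, the determinant and two heat invariants determine the manifold up to finitely many diffeomorphism types. For collapse with bounded curvature we also find the leading term of $\log\det\Delta$, including its constant.
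\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth Riemannian manifold of dimension $n\geq2$, and let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\dots$ be the eigenvalues of its Laplacian $\Delta$. Following Ray and Singer~\cite{RS}, one continues $\zeta_M(z)=\sum_{l\geq1}\lambda_l^{-z}$ meromorphically and sets
\[
 \det(M)=e^{-\zeta_M'(0)}.
\]
When the eigenvalues are known this number can often be evaluated. Cunha and Freitas~\cite{CF} do so for spheres, hemispheres and real projective spaces of every dimension, and review the earlier calculations. For a general metric, however, $\zeta_M'(0)$ is the finite part of a divergent integral, and the definition does not reveal its size, or which features of the geometry govern it.

A flat torus with sides $\ell$ and $1/\ell$ suggests an answer. By Kronecker's limit formula, $-\log\det\sim\pi/(3\ell^2)$ as $\ell\to0$, so the determinant detects a degeneration which is invisible to all the heat invariants. Wolpert~\cite{Wo} showed that on hyperbolic surfaces each pinched geodesic of length $\ell$ likewise contributes $\pi^2/(3\ell)$ to leading order. Osgood, Phillips and Sarnak~\cite{OPS1,OPS2} combined this with uniformization and Polyakov's formula, and used $-\log\det$ as a height function to prove that isospectral sets of surfaces are compact.

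Neither uniformization nor Polyakov's formula is available for $\Delta$ when $n\geq3$, and the results known to us concern special families of metrics. Among them are the local extremal theorems of Richardson~\cite{Ri} and Okikiolu~\cite{Ok}, the asymptotics of Dodziuk and Jorgenson~\cite{DJ} for hyperbolic three-manifolds, and the estimates of Branson, Chang and Yang~\cite{BCY} for conformally covariant operators within a four-dimensional conformal class. Isospectral compactness in dimension three was pursued by other means. It was proved under additional hypotheses by Chang and Yang~\cite{CY}, Anderson~\cite{An91}, and Brooks, Perry and Petersen~\cite{BPP}, and recently in general by Li, Wu and Zhou~\cite{LWZ}, who show that the full spectrum bounds the length of the shortest closed geodesic from below.

The aim of this paper is to determine the size of the determinant for arbitrary metrics, in every dimension and with no restriction on the topology. Put
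\begin{equation}\label{energy}
 k=\Big\lfloor\frac n2\Big\rfloor+1,\qquad
 \en=\sum_{i=0}^{k-2}|\nabla^i\Rm|^{\frac{2k}{i+2}},\qquad
 \E(M)=\Vol(M)+\int_M\en .
\end{equation}
For $n=2,3$ this is simply $\E=\Vol+\int|\Rm|^2$. In general it corresponds to metrics in $H^k$, the first Sobolev space of integer order whose elements are continuous. With $\omega_n$ the volume of the Euclidean unit ball, the \emph{volume radius} at $x$ is
\[
 \nu(x)=\sup\big\{r\in(0,1]:\ \Vol B(x,s)\geq\tfrac12\omega_ns^n\ \text{ for all } s\leq r\big\}.
\]
Our main result, Theorem~\ref{main}, states that whenever $\Vol(M)\geq1$,
\begin{equation}\label{intro1}
 c\int_M\nu^{-n}-C\,\E(M)\ \leq\ -\log\det(M)\ \leq\ C\int_M\nu^{-n}+C\,\E(M),
\end{equation}
with positive constants depending only on $n$.

It follows that, among manifolds of unit volume with $\E$ bounded, the determinant is bounded above and tends to zero if and only if there is collapse (Theorem~\ref{proper}). In dimension three $\E$ is controlled by the heat invariants $a_0$ and $a_2$. Thus bounds on the three numbers $a_0$, $a_2$ and $1/\det$ leave only finitely many diffeomorphism types, and a family of three-manifolds is precompact in the smooth topology exactly when $1/\det$ and each heat invariant are bounded on it (Theorem~\ref{three}). The compactness theorem of~\cite{LWZ} is the case of an isospectral family. Finally, if $|\sec|\leq1$ and $\Vol\geq1$, then along any sequence in which $\E$ stays bounded and $\inf\nu\to0$,
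\begin{equation}\label{intro2}
 -\log\det(M)\ \sim\ \frac{\Gamma(n/2)}{\pi^{n/2}}\int_M\sum_{\gamma}|\gamma|^{-n}\,dx,
\end{equation}
where $\gamma$ runs over the oriented geodesic loops at $x$ of length $0<|\gamma|\leq1$ (Theorem~\ref{asymp}). The leading terms of Kronecker and Wolpert are special cases. As far as we know, \eqref{intro1} and \eqref{intro2} are new for every $n\geq3$. Our constants $c$ and $C$ come from a compactness argument and are not explicit.

As in the Selberg trace formula used in~\cite{Wo}, short loops contribute to $\zeta_M'(0)$ with a positive sign. The difficulty is to show that this is not offset by the divergent terms removed in the regularization, when curvature is controlled only in an integral sense and collapse may occur at many scales at once. We cover $M$ by nearly Euclidean balls which are as large as possible, and show that all but $O(\E)$ of them contribute at least a fixed positive amount. The tools we borrow are finite propagation speed~\cite{CGT}, comparison and convergence theory under integral curvature bounds~\cite{An90,Pe,PW,Ya}, and the control of small eigenvalues by a determinant which is at least one, an idea familiar from~\cite{Lu}.

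Section~\ref{method} describes the method and ends with the proof of~\eqref{intro1}. Section~\ref{appl} contains the applications. The facts we need about integral curvature bounds are gathered in Appendix~\ref{app}.

\section{Method description: one ball at a time}\label{method}

Throughout this section $\Vol(M)\geq1$. Constants $c,C>0$, and those implied by $O(\cdot)$, depend only on $n$ unless a subscript indicates otherwise. We write $\B_r$ for the Euclidean ball of radius $r$ about the origin. Note that $2k>n$, and that replacing $g$ by $r^{-2}g$ multiplies $\int\en$ by $r^{2k-n}$.

\subsection{A local kernel for the determinant}
Fix a smooth radial function $\psi$ of integral one, positive on $\B_{1/2}$ and zero outside, and let $\kappa=\psi*\psi$. The function
\[
 f(\lambda)=\int_{\R^n}\kappa(y)\cos(\lambda y_1)\,dy
\]
is even, Schwartz and nonnegative, with $f(0)=1$. Define
\[
 K_s(x)=s^nf(s\sqrt\Delta)(x,x)\geq0,\qquad
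 \Theta(s)=\sum_{l\geq0}f(s\sqrt{\lambda_l})=s^{-n}\int_MK_s .
\]
The function $K_s$ for $g$ equals $K_1$ for $s^{-2}g$. By finite propagation speed, $K_s(x)$ depends only on the metric near the closed ball $\overline B(x,s)$. On a complete flat manifold $X=\R^n/\Gamma$,
\begin{equation}\label{images}
 K^X_s(y)=\sum_{\gamma\in\Gamma}\kappa\big((\gamma y-y)/s\big).
\end{equation}

The Hadamard parametrix~\cite[Section~17.4]{Ho} gives, for each fixed metric, an expansion $K_s\sim\sum_ju_js^{2j}$ as $s\to0$, uniformly on $M$. Here $u_0=\kappa(0)$ and $u_j$ is a constant multiple of the $j$-th local heat invariant. Thus $u_j$ is a universal linear combination of complete contractions of tensors $\nabla^{i_1}\Rm\otimes\dots\otimes\nabla^{i_q}\Rm$ with $\sum(i_a+2)=2j$. For $1\leq j<k$ each term has at most $2k-4$ derivatives, so we may integrate by parts until no factor carries more than $k-2$. For every smooth $\varphi$ this yields
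\begin{equation}\label{uj}
 \Big|\int_M\varphi u_j\Big|\leq C\sum_{a=0}^{\min(k-2,\,2j-2)}\int_M|\nabla^a\varphi|\,\en^{\frac{2j-a}{2k}} .
\end{equation}
In particular, $A_j=\int_Mu_j$ is $O(\E)$ for $0\leq j<k$.

\begin{lemma}\label{mellin}
Let $T_\infty=\int_1^\infty(\Theta(s)-1)\,ds/s$, which is nonnegative. Then
\[
 \tfrac12\zeta_M'(0)=\int_0^1\!\!\int_M\Big(K_s-\sum_{j<k}u_js^{2j}\Big)\frac{ds}{s^{n+1}}+T_\infty+O(\E).
\]
\end{lemma}
\begin{proof}
We have $\int_0^\infty s^{2z-1}(\Theta-1)\,ds=m(z)\zeta_M(z)$, where $m(z)=\int_0^\infty s^{2z-1}f(s)\,ds=\frac1{2z}+m_0+O(z)$. If $J$ is the sum of the first two terms on the right in the statement, the left-hand side continues to
\[
 J+\sum_{j<k}\frac{A_j}{2z+2j-n}-\frac1{2z}+O(z).
\]
Hence $\zeta_M(0)=O(\E)$ and $\frac12\zeta_M'(0)+m_0\zeta_M(0)=J+O(\E)$.
\end{proof}

\subsection{Charts and a covering}\label{cover}
Let $\eta>0$ be a small constant depending only on $n$. By a \emph{chart of radius $r$ at $x$} we mean a smooth embedding $\Phi:\B_r\to M$ with $\Phi(0)=x$, such that the matrix $G=\Phi^*g$ satisfies
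\[
 \sup|G-I|+r^{k-n/2}\|\partial^kG\|_{L^2(\B_r)}\leq\eta .
\]
Let $\rho(x)$ be the supremum of the radii $r\leq1$ of charts at $x$. The restriction of a chart to a smaller ball, not necessarily concentric, is again a chart, so $\rho$ is $2$-Lipschitz. Also $\rho\leq\nu$, since $\eta$ is small.

Choose a maximal family of disjoint balls $B(x_i,r_i/10)$, $1\leq i\leq N$, with $r_i=\rho(x_i)/100$. Put $B_i=B(x_i,r_i)$ and fix a chart $\Phi_i$ of radius $50r_i$ at $x_i$. By the Lipschitz property, the balls $B(x_i,r_i/4)$ cover $M$, and $r_j\leq\frac32r_i$ whenever $B(x_i,10r_i)$ meets $B(x_j,10r_j)$. Comparing volumes in $\Phi_i$, we see that for each $i$ this happens for at most $C$ indices $j$. Therefore
\begin{equation}\label{Nnu}
 \int_M\nu^{-n}\leq\int_M\rho^{-n}\leq CN .
\end{equation}

We shall repeatedly use the Gagliardo--Nirenberg inequality on a Euclidean ball or on $\R^n$, which, as $H^k\subset L^\infty$, gives
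\begin{equation}\label{GN}
 \|\partial^aU\|_{L^{2k/a}}\leq C\|U\|_{H^k},\qquad 0\leq a\leq k .
\end{equation}
By \eqref{GN} for $G$ and H\"older's inequality, the norms $\sum_{a\leq k}\|\partial^a\varphi\|_{2k/a}$ and $\sum_{a\leq k}\|\nabla^a\varphi\|_{2k/a}$ are equivalent in $\Phi_i$, once the metric and the chart have been rescaled so that $r_i=1$. The second norm does not refer to a chart. Take a fixed cutoff $\chi\geq0$ equal to one on $\B_{1/2}$ and supported in $\B_{3/4}$, and set $\chi_i=\chi(\Phi_i^{-1}/r_i)$ and $\varphi_i=\chi_i/\sum_j\chi_j$. We obtain a partition of unity with $\varphi_i$ supported in $B_i$, with $\int\varphi_i\geq cr_i^n$, and with both rescaled norms of $\varphi_i$ at most $C$.

\subsection{Small scales: a uniform expansion}
We need the expansion of $K_s$ with a remainder of order $s^{2k}$, although only $k$ derivatives of the metric are under control. We obtain it after integration in $x$, which allows derivatives to be shared among factors.

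\begin{lemma}\label{smooth}
There are $\eta_0>0$ and a smooth function $F$ on the ball $\|h\|_{H^k(\B_3)}<\eta_0$ of symmetric matrix functions, bounded together with each of its derivatives, such that $K_1(\Phi(0))=F(h)$ for every smooth embedding $\Phi:\B_3\to M$ with $\Phi^*g=I+h$ and $h$ in this ball.
\end{lemma}
\begin{proof}
Multiply $h$ by a fixed cutoff equal to one on $\B_2$. This gives a metric $G$ on $\R^n$ with the same value of $K_1(0)$. Put $w=\sqrt{\det G}$ and $P=-\partial_awG^{ab}\partial_b+w$. Multiplication by an element of the algebra $H^k$ is bounded on $H^j$ for $|j|\leq k$. So for small $\eta_0$ the operator $P:H^{j+1}\to H^{j-1}$ is invertible, and $Q=(1+\Delta_G)^{-1}=P^{-1}w:H^j\to H^{j+1}$ is given by a convergent power series in $h$.

The function $\theta(\mu)=\mu^{-2k}f(\sqrt{\mu^{-1}-1})$ on $(0,1]$ extends to an element of $C_c^\infty(\R)$, and $f(\sqrt{\Delta_G})=Q^k\theta(Q)Q^k$. The operator $\widetilde Q=w^{1/2}Qw^{-1/2}$ is bounded and self-adjoint on $L^2(dy)$. Writing $\theta(\widetilde Q)$ as a Fourier integral of $e^{i\tau\widetilde Q}$ and using Duhamel's formula, we see that it is a smooth function of $\widetilde Q$ with bounded derivatives. Since the Dirac mass $\delta_0$ lies in $H^{-k}$, we may take
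\[
 F(h)=\big\langle\delta_0,\ Q^kw^{-1/2}\theta(\widetilde Q)w^{1/2}Q^kw^{-1}\delta_0\big\rangle .\qedhere
\]
\end{proof}

We now fix $\eta$ much smaller than $\eta_0$. In particular, $K_s\leq C$ on $B_i$ for $s\leq r_i$.

\begin{lemma}\label{small}
For every $i$ and $0<s\leq r_i$,
\[
 \Big|\int_M\varphi_i\Big(K_s-\sum_{j<k}u_js^{2j}\Big)\Big|\leq Cr_i^{\,n}\Big(\frac s{r_i}\Big)^{2k}.
\]
\end{lemma}
\begin{proof}
Rescale so that $r_i=1$ and work in $\Phi_i$. Cut off $G-I$ outside $\B_{10}$ and let $U=(G-I,\varphi_i\sqrt{\det G})$. This is a smooth compactly supported function on $\R^n$ with $\|U\|_{H^k}\leq C$, whose first component has norm at most $C\eta$.

For a function $Y$ on $\R^n$ and $0\leq\sigma\leq1$, write $Y_{x,\sigma}(y)=Y(x+\sigma y)$ for $y\in\B_3$, and $|Y|_\sigma(x)=\|Y_{x,\sigma}\|_{H^k(\B_3)}$. Since $k>n/2$, we have $|Y|_\sigma\leq C\|Y\|_{H^k}$. By Minkowski's inequality,
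\begin{equation}\label{mink}
 \big\||Y|_\sigma\big\|_{p}\leq C\sum_{b\leq k}\sigma^b\|\partial^bY\|_p,\qquad 2\leq p\leq\infty .
\end{equation}
Put $\widetilde F(h,\phi)=\phi(0)F(h)$, fix $\beta\in C_c^\infty(\R^n)$ equal to one on $\B_1$, and define
\[
 J(\sigma,Y)=\int\beta(x)\widetilde F(Y_{x,\sigma})\,dx .
\]
By Lemma~\ref{smooth}, $\int_M\varphi_iK_s=J(s,U)$. For smooth $Y$, the derivative $\partial_\sigma^lJ(\sigma,Y)$ is a linear combination of the integrals
\begin{equation}\label{terms}
 \int\beta\; d^q\widetilde F(Y_{x,\sigma})\big[y^{\alpha_1}(\partial^{\alpha_1}Y)_{x,\sigma},\dots,y^{\alpha_q}(\partial^{\alpha_q}Y)_{x,\sigma}\big]\,dx,\qquad\sum|\alpha_a|=l .
\end{equation}
In particular, $J_l(Y)=\partial_\sigma^lJ(0,Y)/l!$ is a sum of integrals $\int\beta\,\Psi(Y)\prod\partial^{\alpha_a}Y$, where the functions $\Psi$ are smooth with bounded derivatives.

Take $\vartheta\in C_c^\infty(\R^n)$ with integral one and vanishing moments of orders $1,\dots,2k-1$. Let $V$ be the convolution of $U$ with $s^{-n}\vartheta(\cdot/s)$, and let $W=U-V$. From \eqref{GN} and \eqref{mink},
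\begin{equation}\label{VW}
 \big\||\partial^aV|_\sigma\big\|_{2k/a}\leq C,\qquad\|\partial^bW\|_{2k/a}\leq Cs^{a-b}\qquad(\sigma\leq s,\quad 0\leq b\leq a\leq k).
\end{equation}
Moreover $|\widehat W(\xi)|\leq C\min(1,|s\xi|^{2k})|\widehat U(\xi)|$. Taking $\widehat W_\alpha$ to be suitable multiples of $\xi^\alpha|\xi|^{-2k}\widehat W$, we obtain
\begin{equation}\label{Wa}
 W=\sum_{|\alpha|=k}\partial^\alpha W_\alpha,\qquad\|\partial^bW_\alpha\|_2\leq Cs^{2k-b}\quad(0\leq b\leq2k).
\end{equation}

\emph{Step 1: $J(s,V)=\sum_{l<2k}J_l(V)s^l+O(s^{2k})$.} Consider \eqref{terms} with $Y=V$, $l=2k$ and $\sigma\leq s$. At most one entry carries more than $k$ derivatives. If there is one, integrate by parts in $x$ until it carries exactly $k$. The derivatives removed fall on $\beta$, on the other entries, or on the argument $V_{x,\sigma}$, in which case they create new entries. Now each entry has at most $k$ derivatives and the total is at most $2k$. By H\"older's inequality and \eqref{VW}, $|\partial_\sigma^{2k}J(\sigma,V)|\leq C$, and Taylor's formula applies.

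\emph{Step 2: $J(s,U)-J(s,V)=O(s^{2k})$.} We have
\[
 \widetilde F(U_{x,s})-\widetilde F(V_{x,s})=d\widetilde F(V_{x,s})[W_{x,s}]+O\big(|W|_s(x)^2\big).
\]
The last term has integral $O(s^{2k})$ by \eqref{mink} and \eqref{VW}. In the first, insert \eqref{Wa} and move the $k$ derivatives off $W_\alpha$. The result is bounded by integrals over the support of $\beta$ of $|W_\alpha|_s\prod|\partial^{a_j}V|_s$ with $\sum a_j\leq k$. The first factor is $O(s^{2k})$ in $L^2$, and the product is bounded in $L^2$.

\emph{Step 3: $J_l(U)-J_l(V)=O(s^{2k-l})$ for $l<2k$.} Let $Y=V+\tau W$ with $0\leq\tau\leq1$, which is bounded in $H^k$. Then $\frac d{d\tau}J_l(Y)$ is a sum of terms
\[
 \int\tilde\beta\,\Psi(Y)\,\partial^bW\prod\partial^{a_j}Y,\qquad d=\sum a_j,\quad b+d\leq l,
\]
where $\tilde\beta$ is $\beta$ or one of its derivatives, and where we have integrated by parts to make every $a_j\leq k$. If $d\geq k$, the product is bounded in $L^{2k/d}$, and \eqref{VW} with $a=2k-d$ gives the bound $Cs^{2k-d-b}$. If $d<k$, insert \eqref{Wa} and move $k-d$ derivatives off $W_\alpha$. This leaves $\partial^{b+d}W_\alpha$ paired with a function bounded in $L^2$, and gives the same bound.

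Together, the three steps show that $J(s,U)=\sum_{l<2k}J_l(U)s^l+O(s^{2k})$ for all $s\leq1$. The numbers $J_l(U)$ do not depend on $s$. By uniqueness of asymptotic expansions, they vanish for odd $l$ and equal $\int\varphi_iu_j$ for $l=2j$.
\end{proof}

This allows us to remove the curvature terms from Lemma~\ref{mellin}. For a parameter $L\geq600$, let $t_i=\min(Lr_i,1)$ and
\[
 P_i=\int_{r_i/L}^{t_i}\int_M\varphi_i\big(K_s-\kappa(0)\big)\frac{ds}{s^{n+1}},\qquad
 T_i=\int_{t_i}^1\int_M\varphi_iK_s\frac{ds}{s^{n+1}}\geq0 .
\]

\begin{proposition}\label{decomp}
We have
\[
 \tfrac12\zeta_M'(0)=\sum_iP_i+\sum_iT_i+T_\infty+O(N/L)+O_L(\E).
\]
\end{proposition}
\begin{proof}
Insert $1=\sum\varphi_i$ in Lemma~\ref{mellin}. For each $i$, the range $s\leq r_i/L$ contributes $O(1/L)$ by Lemma~\ref{small}, and the term $u_0$ in the range $t_i<s<1$ contributes $O(L^{-n})$.

There remain the terms $u_j$ with $1\leq j<k$, in the range $r_i/L<s<1$. The number $\varepsilon_i=r_i^{2k-n}\int_{B_i}\en$ is at most $C$, by \eqref{GN} in $\Phi_i$. Hence \eqref{uj} and H\"older's inequality give $|\int\varphi_iu_j|\leq Cr_i^{n-2j}\varepsilon_i^{1/k}$. As $2j\leq n<2k$, these terms contribute at most
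\[
 C_L(1+|\log r_i|)\,\varepsilon_i^{1/k}\leq C_L\Big(\int_{B_i}\en\Big)^{1/k}\leq\frac1L+C_L\int_{B_i}\en .
\]
Now sum over $i$, using the bounded overlap of the balls.
\end{proof}

\subsection{Intermediate scales: flat models}
Call an index $i$ \emph{$R$-good} if
\[
 r_i\leq\frac1R\qquad\text{and}\qquad r_i^{2k-n}\int_{B(x_i,Rr_i)}\en\leq\frac1R ,
\]
and \emph{$R$-bad} otherwise. Near a good ball there is almost no curvature, so only a short loop can prevent the chart from being larger.

\begin{lemma}\label{good}
There are $c_1,C_1>0$, depending only on $n$, with the following property. For each $L\geq600$ there is $R\geq L$ such that every $R$-good index satisfies $P_i\geq c_1$, and $\nu\leq C_1r_i$ on $B_i$.
\end{lemma}
\begin{proof}
Take any sequence of manifolds, each with an $R$-good index $i$, where $R\to\infty$. It suffices to prove both assertions along a subsequence. Rescale so that $r_i=1$. By Lemma~\ref{flat}, a subsequence converges, with base points $x_i$, to a complete flat manifold $(X,x)$, where $X=\R^n/\Gamma$. There is no chart of radius greater than $100$ at $x_i$, so the same lemma gives $\inj_X(x)\leq100$. Thus some $\gamma\in\Gamma\setminus\{1\}$ moves a lift of $x$ by at most $200$, and moves the points within distance $2$ of that lift by at most $204$.

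We claim that
\begin{equation}\label{Kconv}
 K_s\to K_s^X\quad\text{in }L^1(B(x,2)),\text{ uniformly for }1/L\leq s\leq L .
\end{equation}
By finite propagation speed, we may compute these kernels with the Dirichlet Laplacian of a fixed smooth bounded domain containing $B(x,L+3)$. The metrics converge uniformly on that domain. Its eigenvalues therefore converge, and are uniformly comparable to their limits, by the min-max principle. Along a subsequence, the eigenfunctions converge in $L^2$ to an orthonormal eigenbasis. As $f$ decreases rapidly, \eqref{Kconv} follows.

By \eqref{images}, $K_s^X-\kappa(0)$ is nonnegative, and on $B(x,2)$ it is at least $\min_{|z|\leq1/2}\kappa(z)>0$ when $408\leq s\leq600$. Since $\int\varphi_i\geq c$, the first assertion follows from \eqref{Kconv}.

As $\gamma$ has no fixed point, it has infinite order. For $y\in B(x,2)$, the translates of a Dirichlet domain centred at a lift of $y$ by $1,\gamma,\gamma^2,\gamma^3$ show that $4\Vol B(y,s)\leq\omega_n(s+612)^n$. So $\Vol B(y,C_1)\leq\frac13\omega_nC_1^n$ for a suitable $C_1$. Volumes of balls converge, and the second assertion follows.
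\end{proof}

\begin{lemma}\label{bad}
For $R\geq1$, the number of $R$-bad indices is at most $C_R\,\E$.
\end{lemma}
\begin{proof}
At most $CR^n\Vol(M)$ indices have $r_i>1/R$. For $r=2^{-m}$, $m\geq0$, let $S$ be the set of centres of the remaining bad balls with $r/2<r_i\leq r$. Let $S'$ be a maximal $2Rr$-separated subset of $S$. The balls of radius $Rr$ about the points of $S'$ are disjoint, and each has $\int\en\geq r^{n-2k}/R$. Hence $\#S'\leq Rr^{2k-n}\E$.

The disjoint balls $B(x_i,r_i/10)$ with $x_i\in S$ lie within distance $3Rr$ of $S'$. Applying \eqref{upper} to each Voronoi cell of $S'$ gives
\[
 cr^n\,\#S\leq C(Rr)^n\,\#S'+C(Rr)^{2k}\int_M|\Rm|^k\leq C_Rr^{2k}\E .
\]
Thus $\#S\leq C_Rr^{2k-n}\E$, and we may sum over $m$.
\end{proof}

\subsection{Large scales: a spanning tree}
Let $v_i=\Vol B_i$, and let $\bar u_i$ be the mean of a function $u$ on $B_i$. The Euclidean Poincar\'e inequality on the sets $\Phi_i(\B_{5r_i})$ gives
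\begin{equation}\label{poinc}
 \sum_ir_i^{-2}\int_{B_i}|u-\bar u_i|^2+\sum_{B_i\cap B_j\neq\emptyset}r_i^{-2}v_i|\bar u_i-\bar u_j|^2\leq C\|\nabla u\|_2^2 .
\end{equation}
The intersection graph of the balls $B_i$ is connected. Choose a spanning tree, rooted at an index $o$ of largest radius, and let $p(i)$ be the parent of $i\neq o$. Define an $(N-1)\times N$ matrix $D$ by
\[
 (Dz)_i=z_i-(v_i/v_{p(i)})^{1/2}z_{p(i)},\qquad i\neq o .
\]
It has norm at most $C$, and deleting the column $o$ leaves a matrix which, suitably ordered, is triangular with unit diagonal. For $z(u)=(\sqrt{v_i}\,\bar u_i)_i$ we have $(Dz(u))_i=\sqrt{v_i}(\bar u_i-\bar u_{p(i)})$.

\begin{lemma}\label{loweig}
We have $T_\infty\leq CN+C\sum_l(1+\lambda_l)^{-2k}$.
\end{lemma}
\begin{proof}
Let $0=\mu_0<\mu_1\leq\dots\leq\mu_{N-1}\leq C$ be the eigenvalues of $D^TD$. By the Cauchy--Binet formula, $\prod_{l\geq1}\mu_l=\det DD^T\geq1$. Suppose that $\lambda_l\leq c_0$, with $c_0$ small. On the span of the first $l+1$ eigenfunctions, \eqref{poinc} and $r_i\leq1$ give $|z(u)|^2\geq\frac12\|u\|_2^2$ and $|Dz(u)|^2\leq C\lambda_l\|u\|_2^2$. Hence $l<N$ and $\mu_l\leq C\lambda_l$. Consequently
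\[
 \sum_{0<\lambda_l\leq c_0}\log\frac1{\lambda_l}\leq\sum_{l=1}^{N-1}\log\frac C{\mu_l}\leq CN .
\]
Since $T_\infty=\sum_{l\geq1}\int_{\sqrt{\lambda_l}}^\infty f(\sigma)\,d\sigma/\sigma$, the lemma follows.
\end{proof}

\begin{lemma}\label{large}
We have $|P_i|\leq C_L$ for all $i$, and $\sum_iT_i+T_\infty\leq CN$.
\end{lemma}
\begin{proof}
Let $A=D^T\diag(r_i^{-2})_{i\neq o}D$. Then $|z(u)|^2\leq C\|u\|_2^2$ and, by \eqref{poinc}, $z(u)^TAz(u)\leq C\|\nabla u\|_2^2$. Take $x\in B_i$ and $s\geq r_i$. By the Cauchy--Schwarz inequality,
\[
 v_i\bar u_i^2\leq C\big[(1+s^2A)^{-1}\big]_{ii}\,\|(1+s^2\Delta)^ku\|_2^2 .
\]
The interior $L^p$--$L^q$ estimates for uniformly elliptic operators in divergence form, iterated in $\Phi_i$, together with the Poincar\'e inequality, give
\[
 r_i^n|u(x)-\bar u_i|^2\leq C\Big(r_i^2\|\nabla u\|_2^2+\sum_{l=1}^kr_i^{4l}\|\Delta^lu\|_2^2\Big)\leq C\frac{r_i^2}{s^2}\|(1+s^2\Delta)^ku\|_2^2 .
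\]
The supremum of $|u(x)|^2/\|(1+s^2\Delta)^ku\|_2^2$ is $(1+s^2\Delta)^{-2k}(x,x)$, so
\begin{equation}\label{point}
 s^{-n}K_s(x)\leq C(1+s^2\Delta)^{-2k}(x,x)\leq Cr_i^{-n}\Big(\frac{r_i^2}{s^2}+\big[(1+s^2A)^{-1}\big]_{ii}\Big)\leq Cr_i^{-n}.
\end{equation}
Since also $K_s\leq C$ on $B_i$ for $s\leq r_i$, we get $|P_i|\leq C_L$. Taking $s=1$ and using Lemma~\ref{loweig}, we get $T_\infty\leq CN$.

For the sum of the $T_i$, consider $H_s=A+\diag\big(\max(s,r_i)^{-2}\big)$. As $H_s\leq A+s^{-2}$,
\[
 -\frac d{ds}\log\det H_s=\frac2{s^3}\sum_{r_i<s}[H_s^{-1}]_{ii}\geq\frac2s\sum_{r_i<s}\big[(1+s^2A)^{-1}\big]_{ii}.
\]
By \eqref{point}, it follows that $\sum_iT_i\leq CN+C\log(\det H_0/\det H_1)$. Hadamard's inequality gives $\det H_0\leq C^N\prod_ir_i^{-2}$. On the other hand, $\det H_1=\det(A+1)$ is at least the principal minor of $A$ obtained by deleting $o$, which equals $\prod_{i\neq o}r_i^{-2}$. Finally $Nr_o^n\geq c\Vol(M)\geq c$, so $\log(1/r_o)\leq CN$.
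\end{proof}

\subsection{Recovering the determinant}

\begin{thm}\label{main}
For each $n\geq2$ there are $c,C>0$ such that every closed connected Riemannian $n$-manifold with $\Vol(M)\geq1$ satisfies
\[
 c\int_M\nu^{-n}-C\,\E(M)\ \leq\ -\log\det(M)\ \leq\ C\int_M\nu^{-n}+C\,\E(M).
\]
\end{thm}
\begin{proof}
Given $L$, take $R$ from Lemma~\ref{good}. Lemmas~\ref{good}, \ref{bad} and~\ref{large} give $\sum P_i\geq c_1N-C_L\E$. Since $T_i$ and $T_\infty$ are nonnegative, Proposition~\ref{decomp} yields $\frac12\zeta_M'(0)\geq(c_1-C/L)N-C_L\E$. Fixing $L$ large, we obtain
\begin{equation}\label{Nbound}
 c_1N\leq\zeta_M'(0)+C\E ,
\end{equation}
and the lower bound follows from \eqref{Nnu}.

Proposition~\ref{decomp} and Lemma~\ref{large} also give $\zeta_M'(0)\leq CN+C\E$. By Lemma~\ref{good}, each good index has $\int_{B_i}\nu^{-n}\geq c$. With Lemma~\ref{bad} this shows that $N\leq C\int_M\nu^{-n}+C\E$, which proves the upper bound.
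\end{proof}

\section{Applications}\label{appl}

\subsection{Properness of the determinant}
Precompactness is always understood up to diffeomorphism.

\begin{thm}\label{proper}
Let $\mathcal F$ be a family of closed connected Riemannian $n$-manifolds of unit volume with $\E\leq\Lambda$. Then $\det(M)\leq e^{C\Lambda}$ on $\mathcal F$, and
\[
 \inf_{M\in\mathcal F}\det(M)>0\quad\Longleftrightarrow\quad\inf_{M\in\mathcal F}\ \inf_{x\in M}\nu(x)>0 .
\]
When these conditions hold, $\mathcal F$ has bounded diameter, is precompact in the $C^\alpha$ topology for some $\alpha>0$, and contains finitely many diffeomorphism types.
\end{thm}
\begin{proof}
The bound on $\det$ and the implication from right to left are immediate from Theorem~\ref{main}. If $\det$ is bounded away from zero, then $N$ is bounded by \eqref{Nbound}. The intersection graph is connected, so $r_i\geq(2/3)^Nr_o\geq c(2/3)^NN^{-1/n}$ for all $i$. Thus $\rho$, and with it $\nu$, is bounded away from zero, and the diameter is at most $N$. Theorem~\ref{compact} completes the proof.
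\end{proof}

\subsection{Three-manifolds}
For $n=3$ write $\sum_le^{-t\lambda_l}\sim(4\pi t)^{-3/2}\sum_ja_jt^j$. If $S$ is the scalar curvature, then
\[
 a_0=\Vol(M),\qquad a_2=\frac1{120}\int_M\big(S^2+2|\Ric|^2\big).
\]
Since $|\Rm|^2=4|\Ric|^2-S^2$, we have $\E\leq a_0+240a_2$, and the curvature hypothesis becomes spectral. We write $\rank\pi_1(M)$ for the least number of generators of the fundamental group.

\begin{thm}\label{three}
The following hold for closed connected Riemannian three-manifolds.
\begin{enumerate}
\item[(i)] There are universal constants $c,C>0$ such that
\[
 \log\frac{\det(M)}{a_0^{2/3}}+c\,\rank\pi_1(M)\leq C\big(1+a_0^{1/4}a_2^{3/4}\big).
\]
\item[(ii)] For each $\Lambda>0$, the manifolds for which $a_0$, $a_2$ and $1/\det$ are at most $\Lambda$ form a $C^\alpha$-precompact family with finitely many diffeomorphism types.
\item[(iii)] A family is precompact in the $C^\infty$ topology if and only if $1/\det$ and each $a_j$ are bounded on it.
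\end{enumerate}
\end{thm}
\begin{proof}
(i) Since $\zeta_M(0)=-1$, both $\det/a_0^{2/3}$ and $b=a_0^{1/4}a_2^{3/4}$ are scale invariant. Rescale so that $a_0=1+b$. Then $a_2\leq b$ and $\E\leq C(1+b)$. The union of two intersecting balls $B_i$ lies in a chart, so the fundamental group of the intersection graph maps onto $\pi_1(M)$. Hence $\rank\pi_1(M)\leq CN$, and (i) follows from \eqref{Nbound}.

(ii) By (i) the volume is also bounded away from zero. We may therefore rescale to unit volume and apply Theorem~\ref{proper}.

(iii) Necessity follows from the continuity of the $a_j$ and from Theorem~\ref{proper}. For sufficiency, rescale to unit volume as in (ii). The proof of Theorem~\ref{proper} bounds $\rho$ from below, so the Sobolev inequalities hold with uniform constants. What remains is the argument of~\cite{An91,BPP}, which we recall.

By~\cite{BGO}, for $m\geq2$ the number $(-1)^ma_{m+2}$ is a combination with positive coefficients of $\int|\nabla^mS|^2$ and $\int|\nabla^m\Ric|^2$, plus integrals of contractions of $q\geq3$ factors $\nabla^{i_a}\Rm$ with $i_a<m$ and $\sum(i_a+2)=2m+4$. Let $y_i$ be the norm of $\nabla^i\Rm$ in $L^{(2m+4)/(i+2)}$. Then $y_i^2\leq C_my_{i-1}y_{i+1}$ for $0<i<m$ by~\cite[Theorem~12.1]{Ha}. So each of the latter integrals is at most $C_my_0^{q-\sigma}y_m^\sigma$, where $\sigma=\sum i_a/m<2$. Young's inequality now gives
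\[
 y_m^2\leq C_m\Big(|a_{m+2}|+\int_M|\Rm|^{m+2}\Big).
\]
As $\|\Rm\|_2$ is bounded, the Sobolev and interpolation inequalities give $\|\Rm\|_\infty\leq C'(1+y_m)^{3/(2m)}$, with $C'$ uniform on the family. The last integral is therefore at most a uniform multiple of $(1+y_m)^{3/2}$, and $y_m$ is bounded. Hence every derivative of the curvature is uniformly bounded. Together with the bounds on $\nu$ and on the diameter, this gives precompactness by the Cheeger--Gromov theorem.
\end{proof}

\begin{remark}
The determinant cannot be omitted from (ii) or (iii). Every heat invariant is bounded on the family of all round lens spaces of unit volume.
\end{remark}

\subsection{Collapse with bounded curvature}
When $|\sec|\leq1$, the map $\exp_x$ is a local diffeomorphism on the ball of radius $\pi$, and we may define
\[
 \Lo(M)=\int_M\ \sum_{\substack{v\in T_xM,\ 0<|v|\leq1\\ \exp_xv=x}}|v|^{-n}\,dx .
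\]

\begin{thm}\label{asymp}
For each $n\geq2$ and $\varepsilon>0$ there is $C_\varepsilon$ such that every closed connected Riemannian $n$-manifold with $|\sec|\leq1$ and $\Vol(M)\geq1$ satisfies
\[
 \Big|\log\det(M)+\frac{\Gamma(n/2)}{\pi^{n/2}}\,\Lo(M)\Big|\leq\varepsilon\,\Lo(M)+C_\varepsilon\,\E(M).
\]
For $n=2,3$ one may replace $\E(M)$ by $\Vol(M)$.
\end{thm}
\begin{proof}
For $s\leq1$ put $\widetilde K_s(x)=\sum\kappa(v/s)$, summed over all $v\in T_xM$ with $\exp_xv=x$. Define $\widetilde P_i$ and $\widetilde T_i$ as before, with $\widetilde K_s$ in place of $K_s$.

Lifting a minimizing segment from $x$ to $y\in B(x,s)$ at each such $v$ with $|v|\leq s$ produces distinct preimages of $y$ of norm less than $2s$. So there are at most $Cs^n/\Vol B(x,s)$ such vectors. The Li--Yau bound $e^{-t\Delta}(x,x)\leq C/\Vol B(x,\sqrt t)$ for $t\leq1$, see~\cite{LY}, and volume comparison control the resolvent in the same way. Thus, for $s\leq1$,
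\begin{equation}\label{LY}
 s^{-n}K_s(x)+s^{-n}\widetilde K_s(x)+(1+s^2\Delta)^{-2k}(x,x)\leq\frac C{\Vol B(x,s)} .
\end{equation}
Put $N_1=\int_Mdx/\Vol B(x,1)$. The injectivity radius on $B_i$ is at least $cr_i$ by~\cite{CGT}, so $\widetilde K_s=\kappa(0)$ there for $s\leq r_i/L$ when $L$ is large. Since $\int\kappa=1$, we have $2\int_0^\infty\kappa(v/s)s^{-n-1}ds=c_n|v|^{-n}$ with $c_n=\Gamma(n/2)\pi^{-n/2}$. The range $s>1$ contributes $O(1)$ for each $v$, and hence
\begin{equation}\label{Ldecomp}
 \tfrac12c_n\Lo=\sum_i\widetilde P_i+\sum_i\widetilde T_i+O(N_1).
\end{equation}
We compare this with Proposition~\ref{decomp}.

\emph{Large scales.} As $\Vol(M)\geq1$, the diameter is at least $c$. For $t\leq c$, a ball of radius $t$ centred at distance $2t$ from $x$ shows that $\Vol B(x,3t)\geq(1+c)\Vol B(x,t)$. Hence there is $\delta=\delta(n)\in(0,1)$ such that $\Vol B(x,s)\geq c(s/r_i)^\delta r_i^n$ for $x\in B_i$ and $r_i\leq s\leq1$. With \eqref{LY} this gives
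\[
 \sum_i(T_i+\widetilde T_i)\leq CL^{-\delta}N,\qquad N_1\leq C\sum_ir_i^\delta\leq CL^{-\delta}N+C_L\Vol(M).
\]
Now cover $M$ by the unit balls about a maximal $1$-separated set. There are at most $CN_1$ of them, each meets at most $C$ others, and intersecting balls have comparable volumes. By Buser's Poincar\'e inequality~\cite{Bu}, they satisfy \eqref{poinc} with all radii equal to one. The proof of Lemma~\ref{loweig} used nothing else about the covering. Applying it to this one, and using \eqref{LY}, we find $T_\infty\leq CN_1$.

\emph{Intermediate scales.} By \eqref{LY}, $|\widetilde P_i|\leq C_L$ for all $i$. We claim that $|P_i-\widetilde P_i|\leq1/L$ for $R$-good indices, if $R$ is large in terms of $L$. Take a convergent rescaled sequence as in the proof of Lemma~\ref{good}. In view of \eqref{Kconv}, it suffices to show that $\widetilde K_s\to K_s^X$ uniformly on $B(x,2)$, for $1/L\leq s\leq L$.

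The rescaled sectional curvatures tend to zero uniformly, so the metric pulled back by $\exp_y$ is nearly Euclidean on the ball of radius $10L$. If two loops at $y$ of length at most $2L$ have lifts from the origin with the same endpoint, linear interpolation of the lifts joins them through loops of length at most $3L$. Conversely, loops joined through loops of length at most $4L$ have lifts with the same endpoint. Both statements also hold in $X$. The embeddings which realize the convergence change lengths by a factor $1+o(1)$, and the geodesic loop is the shortest among the loops with a given endpoint of the lift. These embeddings therefore match the geodesic loops of length at most $\frac32L$ on either side injectively with geodesic loops on the other, changing lengths by a factor $1+o(1)$. The number of such loops is bounded and $\kappa$ is radial and continuous, so the claim follows from \eqref{images}.

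Combining these estimates with Lemma~\ref{bad}, Proposition~\ref{decomp}, \eqref{Ldecomp} and \eqref{Nbound}, we obtain
\[
 |\zeta_M'(0)-c_n\Lo|\leq CL^{-\delta}N+C_L\E\leq CL^{-\delta}|\zeta_M'(0)|+C_L\E .
\]
The theorem follows on taking $L$ large. For $n\leq3$, the curvature bound gives $\E\leq C\Vol(M)$.
\end{proof}

If $\E$ is bounded and $\inf\nu\to0$, then $N\to\infty$ as in the proof of Theorem~\ref{proper}. So $\zeta_M'(0)\to\infty$ by \eqref{Nbound}, and Theorem~\ref{asymp} gives \eqref{intro2}.

\begin{remark}
In a hyperbolic collar about a geodesic of length $\ell$, the short loops at distance $t$ from the core have lengths close to $|m|\ell\cosh t$, $m\neq0$. The collar contributes
\[
 \frac1\pi\cdot\frac{\pi^2}3\int_\R\frac{dt}{\ell\cosh t}=\frac{\pi^2}{3\ell}
\]
to leading order, in agreement with~\cite{Wo}. For an example in higher dimensions, let $n=2m+1$ and shrink the Hopf fibres of $\mathbb S^n\to\mathbb{CP}^m$ to length $\ell$. The curvature and its derivatives stay bounded, and the short geodesic loops are the multiples of the fibre. Rescaling to unit volume changes $\log\det$ by $O(|\log\ell|)$. Hence, with $\zeta$ the Riemann zeta function,
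\[
 -\log\det(\mathbb S^n_\ell)\sim\frac{2\zeta(n)\Gamma(n/2)}{\pi^{n/2}}\,\frac{\Vol(\mathbb{CP}^m)}{\ell^{\,n-1}}\qquad(\ell\to0).
\]
\end{remark}

\appendix

\section{Integral curvature bounds and relevant properties}\label{app}

We use the volume comparison of Petersen and Wei for star-shaped sets.

\begin{lemma}[Petersen and Wei~\cite{PW}]\label{PWlemma}
Let $U$ be a measurable union of minimizing segments starting at $x$, and let $v(r)=\Vol(U\cap B(x,r))$. For $0<r<R$,
\[
 \Big(\frac{v(R)}{R^n}\Big)^{\frac1{2k}}\leq\Big(\frac{v(r)}{r^n}\Big)^{\frac1{2k}}+C\Big(R^{2k-n}\int_{U\cap B(x,R)}|\Rm|^k\Big)^{\frac1{2k}} .
\]
In particular,
\begin{equation}\label{upper}
 v(R)\leq CR^n+CR^{2k}\int_U|\Rm|^k .
\end{equation}
\end{lemma}
\begin{proof}
Let $\omega$ be the volume density in polar coordinates at $x$, and put $\phi=(\partial_t\log\omega-(n-1)/t)_+$. Since $k>n/2$, \cite[Lemma~2.2]{PW} gives $\int_0^r\phi^{2k}\omega\,dt\leq C\int_0^r|\Ric|^k\omega\,dt$ along each minimizing segment from $x$. Let $E$ be the integral of $|\Rm|^k$ over $U\cap B(x,R)$. Integrating $\partial_t(t\omega)\leq n\omega+t\phi\omega$ and using H\"older's inequality, we get $rv'\leq nv+CrE^{1/2k}v^{1-1/2k}$ for almost every $r<R$. So the derivative of $(v/r^n)^{1/2k}$ is at most $CE^{1/2k}r^{-n/2k}$, and we integrate. Letting $r\to0$ gives \eqref{upper}.
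\end{proof}

The next statement is the standard convergence theorem under integral curvature bounds, in its local form; see~\cite[Section~2]{An90}, \cite[Section~3]{An97}, \cite[Section~5]{Pe} and~\cite{Ya}.

\begin{thm}[Anderson, Petersen, Yang]\label{compact}
Let $p>n/2$, and let $(M_j,x_j)$ be complete pointed Riemannian $n$-manifolds. Suppose that for each $R$ there are $\Lambda,v>0$ such that, for large $j$,
\[
 \int_{B(x_j,R)}|\Rm|^p\leq\Lambda,\qquad\Vol B(y,r)\geq vr^n\quad\big(y\in B(x_j,R),\ r\leq1\big).
\]
Then a subsequence converges to a complete pointed $n$-manifold in the pointed $C^\alpha$ topology, for some $\alpha>0$, and weakly in $W^{2,p}$ in local harmonic coordinates. If the diameters are bounded, the terms of the subsequence are eventually diffeomorphic to the limit.
\end{thm}

The last lemma is a version of Anderson's argument~\cite{An90}, adapted to the charts of Section~\ref{cover}.

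\begin{lemma}\label{flat}
Let $(M_j,x_j)$ be closed pointed Riemannian $n$-manifolds such that $\inf_j\Vol B(x_j,1)>0$ and $\int_{B(x_j,R)}\en\to0$ for each $R$. Then a subsequence converges in the pointed $C^\alpha$ topology to a complete flat manifold $(X,x)$. If $r<\inj_X(x)$, then along this subsequence there is eventually a chart of radius $r$ at $x_j$.
\end{lemma}
\begin{proof}
For $y\in B(x_j,R)$, the ball $B(y,R+1)$ contains $B(x_j,1)$. Lemma~\ref{PWlemma}, centred at $y$, therefore gives the volume hypothesis of Theorem~\ref{compact}, which we apply with $p=k$. The limit has vanishing curvature in the weak sense, so it is smooth in harmonic coordinates and flat.

Let $r<r'<\inj_X(x)$, and identify $B(x,r')$ with $\B_{r'}$. For the metrics of the sequence, solve the Dirichlet problem on $\B_{r'}$ with the coordinate functions as boundary values. By the Schauder estimates in divergence form, the solutions converge to the coordinate functions in $C^{1,\alpha}_{\rm loc}$. After a translation they give smooth harmonic coordinates centred at $x_j$, on a fixed ball of radius greater than $r$, in which $h=G_j-I$ tends to zero uniformly. In these coordinates
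\begin{equation}\label{harm}
 G_j^{ab}\partial_a\partial_bh=-2\Ric+\mathcal Q(G_j)(\partial h,\partial h),
\end{equation}
with $\mathcal Q$ a quadratic form depending smoothly on $G_j$.

For a fixed cutoff $\chi$, integration by parts gives $\|\chi\partial h\|_{2k}^2\leq C_\chi\|h\|_\infty(\|\chi^2\partial^2h\|_k+\|h\|_\infty)$. The quadratic term can thus be absorbed in the Calder\'on--Zygmund estimate for \eqref{harm}. It follows that $\partial^ah\to0$ in $L^{2k/a}_{\rm loc}$ for $a\leq2$.

Suppose this is known for $a\leq i+1$, where $1\leq i\leq k-2$. Differentiating \eqref{harm} $i$ times expresses $G_j^{ab}\partial_a\partial_b\partial^ih$ as $-2\nabla^i\Ric$ plus products, with bounded coefficients, of derivatives of $h$ whose orders are at most $i+1$ and add up to $i+2$. All these terms tend to zero in $L^{2k/(i+2)}_{\rm loc}$, and hence so does $\partial^{i+2}h$. By induction $\partial^kh\to0$ in $L^2(\B_r)$, which proves the lemma.
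\end{proof}

\end{document}
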